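# On the long-time behavior of the periodically driven Toda lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** The end particle of a semi-infinite Toda lattice is made to move with mean speed $2a$ and to oscillate periodically about this motion. Deift, Kriecherbauer and Venakides observed numerically in 1995 that such a lattice settles into a time-periodic multiphase wave. We prove this for all $|a|<1$ and all nonresonant frequencies, provided that the oscillation is either weak or fast. For $a>1$ we show that the motion is governed by a circle diffeomorphism: it becomes periodic or quasi-periodic, and it locks to subharmonics of the driver on whole intervals of frequencies. The initial state may be any finitely supported perturbation of the state of rest. The proofs rest on a spectral analysis of the $t$-part of the Lax pair.

## 1. Introduction

The driven Toda lattice
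$$\ddot x_n=e^{x_{n-1}-x_n}-e^{x_n-x_{n+1}}\quad(n\ge1),\qquad x_0(t)=2at+h(t),\tag{1.1}$$
is a basic model for the generation of nonlinear waves at a boundary. Here $h$ has period $T$ and frequency $\gamma=2\pi/T$.

For constant $h$, a reflection turns (1.1) into an integrable problem on $\mathbb Z$. These are the Toda shock and rarefaction problems [3, 6, 17]. Behind the wave front, the lattice comes to rest relative to the driver if $|a|<1$, and keeps oscillating if $a>1$.

For nonconstant $h$, reflection is not available. Deift, Kriecherbauer and Venakides [4] found numerically that the lattice approaches a $T$-periodic state. Far from the driver, this state is a multiphase wave, which gains a phase each time $\gamma$ drops below one of a sequence of thresholds $\gamma_k$. For small $h$ and $\gamma\notin\{\gamma_k\}$, they constructed periodic solutions of this form. To our knowledge, it has remained open whether the solution of the initial-boundary value problem converges to such a state. The obstacle, stressed in [8], is that the driven problem is not integrable.

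We prove convergence and also determine what happens for $a>1$. The size of the oscillation is measured by
$$\varepsilon=\max|g|,\qquad g(t)=\int_0^t\Big(\frac{e^{h(t')}}{\mu}-1\Big)dt',\qquad \mu=\frac1T\int_0^Te^{h}\,dt.\tag{1.2}$$
If $h(t)=\delta h_0(\gamma t)$ with $\delta$ bounded, then $\varepsilon=O(\delta/\gamma)$. Thus small $\varepsilon$ covers weak oscillations, and also fast oscillations of any fixed amplitude. Neither $a$ nor the initial perturbation has to be small. For small $\varepsilon$, the results are as follows.

- If $|a|<1$ and $\gamma$ avoids the thresholds $\gamma_k=2(1+a)/k$, the solution converges at rate $t^{-3/2}$ to a $T$-periodic state. Far from the driver, this state has at most as many phases as there are thresholds above $\gamma$ (Theorem 3.1).
- If $a>1$, the solution converges to a periodic or quasi-periodic state, according to the rotation number of a circle map (Theorem 4.1).
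- If $a>1$, every nonconstant profile $h_0$ produces phase locking. On intervals of frequencies, the limit has period $pT$ but not period $T$ (Theorem 5.1).

We do not treat $a=\pm1$, the frequencies $\gamma_k$ when $|a|<1$, or large $\varepsilon$. For $a<-1$ see Remark 2.4.

### 1.1. Comparison with earlier work

- Our starting point is the idea of Lenells and Quirchmayr [10] to treat the $t$-part of a Lax pair, with time-periodic coefficients, as a spectral problem. For NLS, they locate the periodic eigenvalues and the critical points of the discriminant, and the arcs through the latter on which it is real. In our problem such arcs separate stable from unstable spectral parameters. We run a contour through a critical point on the stable side.
- The evolution of Weyl functions under the Toda flow goes back to Moser [13] and Berezanskii [1]. Determining an unknown boundary value by analyticity is the principle of Fokas's global relation [5].
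- For periodically forced equations on the half-line, the works [2, 9, 12] treat linear equations, finite orders of perturbation theory, or solutions assumed to be asymptotically periodic. We make no assumption on the solution.
- The idea that limit points are reflectionless, used in Section 2.2, is Remling's [15]. The passage from a stable cycle to an invariant torus in Section 4 goes back to Levinson [11].

### 1.2. Outline of the paper

Section 2 turns the $t$-part into a closed equation and finds its limits for constant $h$. Sections 3 and 4 treat $|a|<1$ and $a>1$, respectively. Section 5 computes the circle map to first order.

## 2. The Weyl function

Throughout, $h$ is real, smooth and $T$-periodic, with $|h|\le C_0$. The initial data are real, and $x_n(0)=\dot x_n(0)=0$ for all large $n$. The numbers $a$, $C_0$ and the initial data are fixed, and constants may depend on them.

### 2.1. Framework and basic properties

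Put $V(s)=e^s-1-s$. The energy $\mathcal E=\sum_{n\ge1}\frac12\dot x_n^2+\sum_{n\ge0}V(x_n-x_{n+1})$ satisfies $\dot{\mathcal E}=\dot x_0V'(x_0-x_1)$, and $|V'|\le C(1+V)$. Hence (1.1) has a unique global solution in $\ell^2\times\ell^2$.

Let $J(t)$ be the Jacobi matrix with diagonal entries $\dot x_n$ and off-diagonal entries $c_n=e^{(x_n-x_{n+1})/2}$, $n\ge1$. For $|z|<1$, set
$$\lambda=z+\frac1z,\quad \kappa=a-\frac\lambda2,\quad m=\langle e_1,(\lambda-J)^{-1}e_1\rangle,\quad r=\mu e^{2at-x_1},\quad u=\frac{rm}{1+grm}.$$

**Lemma 2.1.** *The function $u(t,\cdot)$ extends meromorphically to $z\in\mathbb C$ and satisfies*
$$\dot u=u^2+2\kappa u(1-gu)+r(1-gu)^2,\qquad u|_{z=0}=0,\qquad r=-2\kappa u|_{z=0}.\tag{2.1}$$
*Moreover $u=P/Q$, where $P,Q$ are entire in $z$, have no common zero, and solve the $t$-part*
$$\dot P=2(\kappa-rg)P+rQ,\qquad \dot Q=-BP,\qquad B:=1-2\kappa g+rg^2.\tag{2.2}$$

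*Proof.* Let $\Lambda$ be the skew-symmetric tridiagonal matrix with $\Lambda_{n+1,n}=c_n/2$. Then (1.1) gives
$$\dot J=[\Lambda,J]+e^{x_0-x_1}e_1e_1^\top.\tag{2.3}$$
With $\phi=(\lambda-J)^{-1}e_1$, we obtain
$$\dot m=\phi^\top\dot J\phi=-c_1\phi_2+e^{x_0-x_1}m^2=1-(\lambda-\dot x_1)m+e^{x_0-x_1}m^2.$$
Hence $\frac d{dt}(rm)=r+2\kappa rm+(1+\dot g)(rm)^2$. Since $1/u=1/(rm)+g$, this gives (2.1).

At $t=0$, the function $m$ is obtained from $f=z$ by finitely many steps
$$f\mapsto(\lambda-\dot x_n-c_n^2f)^{-1}.\tag{2.4}$$
So $u(0,\cdot)$ is a quotient of coprime polynomials. Take these as initial values in (2.2). For $z\ne0$, the solution is holomorphic and nonzero, and $P/Q$ solves the Riccati equation in (2.1). Near $z=0$, we have $P=uQ$ and $Q=Q|_{t=0}\exp(-\int_0^tBu)$, where $Bu$ is holomorphic. ∎

Let $D\ni0$ be a bounded domain. Insert $r=-2(\kappa P/Q)|_{z=0}$ into (2.2). This gives an ordinary differential equation in the Banach space of pairs $(P,Q)$ that are continuous on $\overline D$, holomorphic in $D$, and satisfy $P|_{z=0}=0$. It is defined where $Q|_{z=0}\ne0$. Its right-hand side is smooth in $(g,P,Q)$ and does not contain $\dot g$. We use it to define the flow of (2.1) through poles. In particular:

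**Corollary 2.2.** *At each fixed time, and uniformly on compact sets free of poles, $u$ depends continuously on $\mu$ and on $g$ in the supremum norm.*

Since $\mu$ ranges over a compact interval, it suffices to prove our theorems for $\mu$ near a given value $\mu_0$. The solution with $h\equiv\log\mu_0$, and thus $g=0$, will be called *unforced*.

The coefficients of $rm=u/(1-gu)$ at $\lambda=\infty$ are the moments of $r$ times the spectral measure of $J$. Hence $x_n-2at$ and $\dot x_n$ are smooth functions of $g$ and finitely many Taylor coefficients of $u$ at $z=0$, wherever the Hankel determinants of the moments are positive. The next lemma lets us pass to the limit in these functions.

**Lemma 2.3.** *Suppose that $g(t_j)\to\tilde g$ and $u(t_j,\cdot)\to\tilde u$ uniformly near $z=0$. If a meromorphic continuation of $\tilde u$ takes a nonreal value on the unit circle, then all Hankel determinants of $(\tilde g,\tilde u)$ are positive.*

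*Proof.* The measures have uniformly bounded supports and converge weakly to a nonnegative measure. If a determinant vanished, this measure would have finite support. Then $\tilde u$ would be a real rational function of $\lambda$, and hence real or infinite for $|z|=1$. ∎

**Remark 2.4.** By (2.3), the bottom of the spectrum of $J$ is nondecreasing. For a lattice initially at rest, this gives $\dot x_1\ge-2$. So if $a<-1$, the driver escapes from the lattice, whatever $h$ is.

### 2.2. Leading order asymptotics

We now study the unforced solution for $a>-1$, $a\ne1$. With $v=-\kappa-u$ and $\xi=\kappa^2$, equation (2.1) becomes
$$\dot v=\xi-r-v^2,\qquad\text{that is,}\qquad v=\dot\psi/\psi,\quad\ddot\psi=(\xi-r)\psi.\tag{2.5}$$
Put $\alpha=a-1$, $\beta=a+1$, and
$$R(\xi)=\begin{cases}\xi-\beta^2,&|a|<1,\\ \xi(\xi-\alpha^2)(\xi-\beta^2),&a>1,\end{cases}\qquad\Sigma=\{\xi\in\mathbb R:R(\xi)\le0\}.$$

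The function $\xi$ maps $U=\{|z|<1:\operatorname{Re}\kappa>0\}$ conformally onto $\mathbb C\setminus\Sigma$. Let $y=\sqrt{R(\xi)}$, positive for large positive $\xi$. This identifies $U$ with the upper sheet of the Riemann surface $\mathcal R$ of $y$.

If $|a|<1$, then $\partial U$ has two *corners*, where $|z|=1$ and $\kappa=0$. At all other points of $\partial U$, the identification continues as a local isomorphism into $\mathcal R$. It sends $z=0$ to infinity, and nearby points outside $\overline U$ to the lower sheet.

**Theorem 2.5.** *There is an open set containing $\overline U$, except for the corners, with the following property. Every sequence of times tending to $\infty$ has a subsequence $t_j$ such that, for each $t$, we have $r(t_j+t)\to r_*(t)$, and $v(t_j+t,\cdot)\to v_*(t,\cdot)$ locally uniformly on this set in the spherical metric.*

*If $|a|<1$, then $r_*=\beta^2$ and $v_*=-y$. If $a>1$, then for some $t_*$,*
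$$r_*=\alpha^2+\beta^2-2\nu,\qquad v_*=-\frac{y+\dot\nu/2}{\xi-\nu},\qquad\nu=\alpha^2\operatorname{sn}^2\big(\beta(t-t_*),\alpha/\beta\big).\tag{2.6}$$

*Proof. Step 1: bounds and signs.* The reflection $x_{-n}=2x_0-x_n$ gives a bounded Jacobi matrix on $\mathbb Z$ evolving by the Toda flow. Its norm is conserved [16, Chapter 12]. So $r$, $\dot r$ and $\|J\|$ are bounded, and $u$ is uniformly bounded near $z=0$. For nonreal $z$ with $|z|<1$, both $\operatorname{Im}u$ and $\operatorname{Im}\kappa$ have the sign of $\operatorname{Im}z$. Therefore
$$\operatorname{Im}v\,\operatorname{Im}z<0,\qquad|\operatorname{Im}v|\ge|\operatorname{Im}\kappa|,\qquad|u|\le C/|\operatorname{Im}\kappa|.\tag{2.7}$$

At $t=0$, the first inequality holds on a neighborhood of the closed disc. To see this, call a real rational function $f$ *positive* if $\operatorname{Im}f/\operatorname{Im}z>0$ for nonreal $z$ near the closed disc. Such an $f$ is locally injective at real points, so the quotient has a positive lower bound on a smaller neighborhood. Hence positivity is preserved by $f\mapsto f-c\lambda$, $c>0$. It is also preserved by automorphisms of the upper half-plane. By (2.4), $-v(0,\cdot)$ is positive.

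We shall also use
$$\operatorname{Im}\xi=\operatorname{Re}\kappa\,(|z|^{-2}-1)\operatorname{Im}z,\qquad\frac d{dt}\operatorname{Im}(\bar\psi\dot\psi)=|\psi|^2\operatorname{Im}\xi.\tag{2.8}$$

*Step 2: compactness near the real axis.* Fix $\xi_0\in\mathbb R$, with $\xi_0\ne0$ if $|a|<1$. For nonreal $\xi$ near $\xi_0$, let $v^+$ be the value of $v$ on the upper sheet. If $\xi_0\in\Sigma$, let $v^-$ be its value on the lower sheet. Otherwise, let $v^-$ solve (2.5) with a constant real initial value different from $v^+(0,\xi_0)$. By Step 1,
$$\operatorname{Im}v^+\operatorname{Im}\xi\le0\le\operatorname{Im}v^-\operatorname{Im}\xi\qquad(t\ge0).\tag{2.9}$$
The triple
$$\mathbf F=(F,G,H)=\frac{y}{v^--v^+}\,\big(2,\;v^++v^-,\;2v^+v^-\big)$$
satisfies
$$\dot F=2G,\quad\dot G=H+(\xi-r)F,\quad\dot H=2(\xi-r)G,\quad G^2-FH=R.\tag{2.10}$$

We claim that $\mathbf F(0,\cdot)$ is holomorphic near $\xi_0$. This is clear if $\xi_0\notin\Sigma$. If $\xi_0\in\Sigma$, then $\mathbf F$ is meromorphic in $\xi$, because it is invariant under exchange of the sheets. In the interior of $\Sigma$, the values $v^\pm$ are nonreal conjugates, so there is no pole. At an endpoint, $v(0,\cdot)$ is locally injective, so $v^--v^+$ vanishes to the same order as $y$. If $v$ is infinite there, use $1/v$, which changes $\mathbf F$ into $-(H,G,F)$.

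By (2.10), $\mathbf F(t,\cdot)$ is then holomorphic in a fixed disc for all $t\ge0$. By (2.7) and (2.9), $|\mathbf F|\le C|\operatorname{Im}\xi|^{-3}$. Thus the subharmonic function $|\mathbf F|^{1/4}$ has an integrable majorant independent of $t$. It follows that $\mathbf F$ is uniformly bounded on a smaller disc.

*Step 3: passage to the limit.* Choose $t_j$ so that $r(t_j+\cdot)\to r_*$ locally uniformly. For nonreal $\xi$, any limit of $v^\pm(t_j+\cdot,\xi)$ solves (2.5) with potential $r_*$ and obeys (2.9) on all of $\mathbb R$. By (2.8), the corresponding $\psi$ is square integrable at $\pm\infty$. Since $r_*$ is bounded, this determines the limits $v_*^\pm$, independently of the choices in Step 2. By Vitali's theorem, $\mathbf F(t_j+t,\cdot)$ converges near each $\xi_0$ to a holomorphic continuation of the triple $\mathbf F_*$ built from $v_*^\pm$.

Since $R$ has simple zeros, $\mathbf F_*$ never vanishes. The formulas $v=(G-y)/F=H/(G+y)$ therefore give spherical convergence of $v$ near the points of $\overline U$ over $\xi_0$. Near $z=0$, and near points of $U$ with nonreal $\xi$, convergence follows from the local boundedness of $u$.

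*Step 4: identification.* If $|a|<1$, then $F_*/\sqrt{\beta^2-\xi}$ has nonnegative real part near $\xi=0$ by (2.9), so this singularity is removable. Hence $F_*$ is entire in both cases. For large $|\xi|$, the two points with parameters $\pm\kappa$ lie near $z=0$. They supply a pair $v^\pm=\mp\kappa+O(1/\kappa)$ obeying (2.9). So $F_*=(y/\kappa)(1+O(1/\xi))$.

If $|a|<1$, then $F_*=1$, and (2.10) gives the assertion. If $a>1$, then $F_*=\xi-\nu(t)$, and (2.10) reads
$$R(\xi)=\tfrac14\dot\nu^2+\tfrac12(\xi-\nu)\ddot\nu+(\xi-r_*)(\xi-\nu)^2.\tag{2.11}$$
Hence $\dot\nu^2=4R(\nu)$, $\ddot\nu=2R'(\nu)$ and $r_*+2\nu=\alpha^2+\beta^2$. As $\nu$ is real and bounded, (2.6) follows. ∎

## 3. Subcritical speeds

In this section $|a|<1$ and $\gamma_k=2\beta/k$, $k\ge1$. Let $\mathcal G\subset(0,\infty)$ be a closed subset of $\mathbb R$ that contains no $\gamma_k$. Examples are a single nonresonant frequency, or a closed half-line beyond $\gamma_1$.

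**Theorem 3.1.** *There is an $\varepsilon_0>0$ such that the following holds whenever $\gamma\in\mathcal G$ and $\varepsilon\le\varepsilon_0$.*

1. *Equation (1.1) has a solution $2at+X_n(t)$, with $X_n$ of period $T$ and independent of the initial data, such that for each $n$,*
$$|x_n-2at-X_n|+|\dot x_n-2a-\dot X_n|=O(t^{-3/2}),\qquad t\to\infty.$$
2. *Let $k$ be the number of thresholds above $\gamma$. The essential spectrum of the Jacobi matrix of this periodic solution consists of at most $k+1$ intervals. For each $t$, its entries approach the isospectral torus of this set as $n\to\infty$.*

The proof needs four lemmas. We use the coordinate $\zeta$ defined by
$$\kappa=-\tfrac\beta2(\zeta+\zeta^{-1}),\qquad y=\tfrac\beta2(\zeta-\zeta^{-1}).$$
Then $U$ is the left half of the unit disc, the corners are $\zeta=\pm i$, and $-\kappa-v_*=\beta\zeta$. Moreover,
$$z-z^{-1}=-\frac{1+\zeta}{\zeta}\sqrt{\beta^2(1+\zeta^2)-2\beta(1-a)\zeta}.$$
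The zeros of the radicand have positive real part. So $z$ is holomorphic, and $u$ is meromorphic, in a half-plane $\operatorname{Re}\zeta<c$ with $c>0$.

For large $\sigma$, this half-plane contains the closure of the disc
$$D=\{\zeta:|\zeta|^2-1+2\sigma\operatorname{Re}\zeta<0\}\supset U.$$
The circle $\partial D$ passes through $\pm i$ and is invariant under $\zeta\mapsto-1/\zeta$. On it,
$$\operatorname{Re}(\zeta-\zeta^{-1})=-2\sigma(\operatorname{Re}\zeta)^2/|\zeta|^2.\tag{3.1}$$

**Lemma 3.2.** *If $\sigma$ is large, the unforced solution satisfies $u\to\beta\zeta$ uniformly on $\overline D$ as $t\to\infty$. Moreover, $\partial_\zeta u$ is bounded on $\overline D$, uniformly for large $t$.*

*Proof.* Consider the corner with $\operatorname{Im}z<0$; the other is its conjugate. Here $\kappa$ is a local coordinate, $U$ is the fourth quadrant, and $\operatorname{Im}v(0,\cdot)>0$ on a disc $|\kappa|\le\rho$.

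In the closed first and third quadrants, $\operatorname{Im}\xi\ge0$. There the flow of (2.5) maps the upper half-plane into itself, and so does not increase hyperbolic distances. Together with (2.7), this shows that $f=(v-i)/(v+i)$ satisfies, uniformly in $t$,
$$|f(\kappa)|<1\quad(-\pi\le\arg\kappa\le\tfrac\pi2),\qquad|f(\kappa)-f(-\kappa)|\le C|\kappa|\quad(0\le\arg\kappa\le\tfrac\pi2).$$
On either half-disc $\operatorname{Im}\kappa<0$ or $\operatorname{Re}\kappa>0$, view $f$ as a function of $\xi$ in a slit disc. Its jump is $O(|\xi|^{1/2})$. For $|\kappa|\le\rho/2$, at a fixed angle from the slit, Cauchy's formula gives
$$|\partial_\xi f|\le C+C\int_0^{\rho^2}\frac{x^{1/2}\,dx}{(x+|\xi|)^2}\le C|\xi|^{-1/2}.$$
So $\partial_\kappa f$ is uniformly bounded on closed subsectors of $-\pi<\arg\kappa<\pi/2$. By Theorem 2.5 and Vitali's theorem, $f$ converges uniformly there, and its limit stays away from $1$. Near the corner, $\overline D$ lies in such a subsector.

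It remains to prove uniform convergence near every other point of $\overline D$. If $\sigma$ is large, the points with $|\zeta|\le1$ are covered by the sectors and Theorem 2.5.

The remaining points have $|\zeta|>1$ and $\operatorname{Re}\zeta<0$. Let $v^+$ be the value of $v$ at $1/\zeta\in U$, which has the same $\lambda$ and the reciprocal $z$. By (2.4), $v\ne v^+$ at $t=0$, and hence at all times. The function $d=1/(v-v^+)$ solves $\dot d=1+2v^+d$, and $v^+\to-\sqrt{\xi-\beta^2}$, which has negative real part. So $v\to\sqrt{\xi-\beta^2}=-y$ locally uniformly. ∎

We fix such a $\sigma$ and construct the periodic state. For real $\omega$, the equation $\beta(\zeta-\zeta^{-1})=i\omega$ has one root $\zeta_\omega\in\overline U$. The other root $-1/\zeta_\omega$ lies outside $\overline D$ unless $\omega=\pm2\beta$. Hence
$$Z=\{-1/\zeta_{k\gamma}:k\in\mathbb Z,\ \gamma\in\mathcal G\}$$
is a closed set disjoint from $\overline D$.

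**Lemma 3.3.** *Let $W\supset\overline U$ be a bounded domain, symmetric about the real axis, with $\overline W\cap Z=\emptyset$. For $\gamma\in\mathcal G$ and small $\varepsilon$, equation (2.1) has a $T$-periodic solution $u_p=\zeta(\beta+q)$ with $q=O(\varepsilon)$ in $H^\infty(W)$. It is real for real $\zeta$, and $q$ is unique in a ball independent of $\varepsilon$.*

*Proof.* The equation reads
$$\dot q=L_0q+N_0(g,q),\qquad L_0q=\beta\zeta q-\beta\,\frac{q-q|_{\zeta=0}}{\zeta},$$
where $N_0$ is a polynomial map on $H^\infty(W)$ with $N_0(0,q)=\zeta q^2$. For $\omega\in\gamma\mathbb Z$, the equation $(i\omega-L_0)q=f$ has the unique solution
$$q=-\frac{\zeta f(\zeta)-\zeta_\omega f(\zeta_\omega)}{\beta(\zeta-\zeta_\omega)(\zeta+1/\zeta_\omega)}.$$
By the spectral mapping theorem, $(1-e^{TL_0})/T$ is invertible. So is its limit $-L_0$ at $T=0$. The admissible periods together with $0$ form a compact set, so the inverses are uniformly bounded.

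Thus the periodic problem $\dot q=L_0q+f$ has a solution operator that is uniformly bounded in the supremum norm. The contraction principle completes the proof. ∎

We take $W=W_0\cup D'$, where $D'$ is a disc slightly larger than $D$, and $W_0$ is an admissible domain chosen independently of the initial data. By uniqueness on $W_0$, the solution $u_p$ does not depend on these data.

Let $r_p$ be the coefficient $r$ belonging to $u_p$, and evaluate $B$ at $r=r_p$ from now on. Set
$$A=2Bu_p+2(\kappa-r_pg),\qquad\Omega=\frac1T\int_0^TA\,dt.$$
Both functions differ from $\beta(\zeta-\zeta^{-1})$ by a holomorphic $O(\varepsilon)$. The next lemma shows that the critical values of the Floquet exponent $\Omega$ stay on the imaginary axis.

**Lemma 3.4.** *There are a real $\beta_1=\beta+O(\varepsilon)$ and a holomorphic coordinate $s=\zeta+O(\varepsilon)$ on a fixed neighborhood of $\overline D$ such that $s(0)=0$ and $\Omega=\beta_1(s-s^{-1})$.*

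*Proof.* For $\zeta$ near $i$, the functions $u_p(\cdot,\zeta)$ and $u_p(\cdot,1/\zeta)$ solve the same Riccati equation. Their difference is periodic, stays close to $2i\beta$, and has logarithmic derivative $\frac12(A(\zeta)+A(1/\zeta))$. Hence $\Omega(1/\zeta)=-\Omega(\zeta)$, and so $\Omega(1/\bar\zeta)=-\overline{\Omega(\zeta)}$.

By Rouché's theorem, $\Omega$ has a unique critical point $\zeta_*=i+O(\varepsilon)$ near $i$. The symmetry forces $|\zeta_*|=1$ and $\Omega(\zeta_*)=2i\beta_1$ with $\beta_1$ real. By the maximum principle,
$$\zeta^2(\Omega^2+4\beta_1^2)=(\zeta-\zeta_*)^2(\zeta-\bar\zeta_*)^2\,\Psi,\qquad\Psi=\beta^2+O(\varepsilon).$$
Define $2\beta_1s=\Omega+\zeta^{-1}(\zeta-\zeta_*)(\zeta-\bar\zeta_*)\sqrt\Psi$. The poles at $\zeta=0$ cancel, and the assertions follow. ∎

We now regard $D$ as a disc in the $s$-plane. Let $w$ be a Möbius map of $D$ onto the unit disc with $w(\pm i)=\pm1$. It conjugates $s\mapsto-1/s$ to $w\mapsto1/w$. Write $w=e^{i\varphi}$ on $\partial D$. Then $\Omega$ is a smooth even function of $\varphi$, and $\operatorname{Re}\Omega\le-c\sin^2\varphi$ by (3.1).

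For $f=\sum f_je^{ij\varphi}$ and $0\le\theta\le1$, put
$$\|f\|_\theta=\sum_j(1+|j|)^\theta|f_j|,\qquad[f]_\theta=\|f\sin^4\varphi\|_\theta,\qquad\langle t\rangle=1+|t|.$$
The first is an algebra norm, and $\|f\tilde f\|_1\le\|f\|_1\|\tilde f\|_0+\|f\|_0\|\tilde f\|_1$. If $f$ is holomorphic in $D$, then $[f]_0$ controls $f$ on compact subsets, by the maximum principle for $(w^2-1)^4f$.

The operator $Lf=\Omega f-(\Omega f)|_{s=0}$ is bounded, in each norm $\|\cdot\|_\theta$, on the holomorphic functions that vanish at $s=0$.

**Lemma 3.5.** *For such $f$, $t\ge0$ and $0\le\theta\le1$,*
$$\|e^{tL}f\|_\theta\le C\|f\|_\theta,\qquad[e^{tL}f]_\theta\le C\langle t\rangle^{-1-\theta/2}\|f\|_\theta.$$

*Proof.* By Hölder's inequality, applied to the images of the functions $w^j-w(0)^j$, it suffices to treat $\theta=0,1$. Let $\eta=e^{tL}f$ and $o(\varphi)=\eta(\varphi)-\eta(-\varphi)$. Since $\Omega$ is even, $o=e^{t\Omega}o_0$, where $o_0=o|_{t=0}$. The functions $\eta$ and $o$ have the same Fourier coefficients of positive index, and $\eta_0=-\sum_{j\ge1}\eta_jw(0)^j$. So $\|\eta\|_\theta\le C\|o\|_\theta$.

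The Carlson–Beurling inequality $\|f\|_0^2\le C\|f\|_{L^2}\|f\|_{H^1}$ and the smoothness of $\partial_\varphi\Omega/\sin\varphi$ give
$$\|e^{t\Omega}\sin^j\varphi\|_0\le C_j\langle t\rangle^{-j/2},\qquad\|e^{t\Omega}\sin^4\varphi\|_1\le C\langle t\rangle^{-3/2}.\tag{3.2}$$
Also $\|o_0/\sin\varphi\|_0\le C\|f\|_1$, since $\|\sin j\varphi/\sin\varphi\|_0=j$. The first estimate follows from (3.2) and
$$\partial_\varphi o=e^{t\Omega}\partial_\varphi o_0+te^{t\Omega}\sin^2\varphi\cdot\frac{\partial_\varphi\Omega}{\sin\varphi}\cdot\frac{o_0}{\sin\varphi}.$$

Since $o$ is odd, we have
$$|\eta_j|\le C(1+j)\int|o\sin\varphi|\,d\varphi\le C(1+j)\langle t\rangle^{-1-\theta/2}\|f\|_\theta.$$
The coefficients of $\eta\sin^4\varphi$ with index at least $5$ are those of $o\sin^4\varphi$, which (3.2) controls. The other coefficients involve only $\eta_0,\dots,\eta_8$. This proves the second estimate. ∎

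*Proof of Theorem 3.1. Step 1: normal form.* We have
$$\tfrac d{dt}(u-u_p)=A(u-u_p)+B(u-u_p)^2+(r-r_p)(1-gu)^2.$$
The function $E=\exp\int_0^t(A-\Omega)=1+O(\varepsilon)$ is periodic. On small fixed discs about $s=\pm i$, the quantity $T/|e^{T\Omega}-1|$ is bounded, because $\gamma\in\mathcal G$. So on these discs $\dot K+\Omega K=BE$ has a periodic solution, with $K$ and $\dot K$ uniformly bounded.

Replace $K$ by the polynomial in $s$ of degree at most seven that has the same derivatives of order at most three at $\pm i$. Then $S=BE-\Omega K-\dot K$ vanishes to fourth order at $\pm i$ and has at most a simple pole at $0$. Define $\eta$ by
$$u-u_p=\frac{E\eta}{1-K\eta}.$$
A direct computation gives
$$\dot\eta=\Omega\eta+S\eta^2+(r-r_p)\chi,\qquad\chi=E^{-1}\big((1-gu_p)(1-K\eta)-gE\eta\big)^2.$$
Since $\eta$ vanishes at $s=0$, this is $\dot\eta=L\eta+N$, where $N$ is $S\eta^2+(r-r_p)(\chi-1)$ minus its value at $0$. By (2.1), $|r-r_p|\le C|\partial_s\eta(0)|\le C[\eta]_0$. Hence, while $\|\eta\|_{1/4}\le1$,
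$$\begin{aligned}\|N\|_{1/4}&\le C(\varepsilon+\|\eta\|_{1/4})[\eta]_{1/4},\\ \|N\|_1&\le C(\varepsilon+\|\eta\|_1)[\eta]_0+C\|\eta\|_0[\eta]_1.\end{aligned}\tag{3.3}$$

*Step 2: entry into the small regime.* We have $\|f\|_{1/4}\le C\|f\|_{H^{7/8}}$. So Lemma 3.2 and interpolation give $\|u-\beta\zeta\|_{1/4}\to0$ for the unforced solution. At any fixed large time, this solution is holomorphic near $\overline D$.

Given $\delta>0$, Corollary 2.2 and Lemmas 3.3 and 3.4 therefore provide a time $t_0$ such that $\|\eta(t_0)\|_{1/4}\le\delta$ whenever $\varepsilon$ and $|\mu-\mu_0|$ are small. We measure time from $t_0$.

*Step 3: decay.* Let $b(t)=\sup_{t'\le t}\big(\|\eta(t')\|_{1/4}+\langle t'\rangle^{9/8}[\eta(t')]_{1/4}\big)$. Duhamel's formula, Lemma 3.5 and (3.3) give
$$b\le C\delta+C(\varepsilon+b)b.$$
As a map into the sphere, $\eta$ is jointly continuous. So no pole can reach $\overline D$ while $b$ is bounded. For small $\delta$ and $\varepsilon$, a continuity argument gives $b\le C\delta$ for all times.

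Next let $I(t)=\int_0^t\|N\|_1$. Lemma 3.5 bounds $\sup\|\eta\|_1+\int[\eta]_1$ on $[0,t]$ by $C(\|\eta(0)\|_1+I)$. Then (3.3) yields $I\le C\delta(\varepsilon+\|\eta(0)\|_1+I)$, so $I$ is bounded. We split Duhamel's integral at $t/2$ and use $\theta=1$ on the first half:
$$[\eta(t)]_{1/4}\le C'\langle t\rangle^{-3/2}+C(\varepsilon+\delta)\int_{t/2}^t\langle t-t'\rangle^{-9/8}[\eta(t')]_{1/4}\,dt'.$$
Multiplying by $\langle t\rangle^{3/2}$ and absorbing the last term gives $[\eta]_{1/4}=O(t^{-3/2})$. Thus $u-u_p=O(t^{-3/2})$ near $z=0$.

Each pair $(g(t),u_p(t))$ is therefore a limit as in Lemma 2.3. It takes nonreal values on the unit circle because $u_p=\beta\zeta+O(\varepsilon)$. So the lattice variables are Lipschitz functions of the Taylor coefficients near this compact orbit. This defines $X_n$ and gives the rate. Finally, $2at+X_n$ solves (1.1), being the locally uniform limit of the solutions $x_n(t+jT)-2ajT$. This proves (1).

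*Step 4: the spectrum.* Subtract half the trace from the coefficient matrix of (2.2), with $r=r_p$. Let $M(\lambda)$ be the monodromy matrix over $[t,t+T]$, and let $\Delta=\operatorname{tr}M$. These are real entire functions, and periodicity gives
$$u_p=\frac{M_{11}-M_{22}\pm\sqrt{\Delta^2-4}}{2M_{21}}.$$
Here $M_{21}\not\equiv0$, because $(M-1)/T$ is within $O(\varepsilon)$ of its value for $g=0$, $r=\beta^2$, locally uniformly in $\lambda$.

Let $\mathsf E$ be the closure of $\{\lambda\in\mathbb R:\Delta^2<4\}$. The formula shows that the Weyl function is meromorphic off $\mathsf E$ and has nonreal boundary values almost everywhere on $\mathsf E$. So $\mathsf E$ is both the essential spectrum and an essential support of the absolutely continuous spectrum. It lies in a fixed compact set, since $u_p$ is uniformly bounded near $z=0$.

From $\Delta^2-4=(M_{11}-M_{22})^2+4M_{12}M_{21}$, we obtain
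$$T^{-2}(\Delta^2-4)=4T^{-2}\sinh^2\big(T\sqrt{\kappa^2-\beta^2}\big)+O(\varepsilon).$$
The real zeros of the leading term are the simple zeros $\kappa=\pm\beta$ and the double zeros $\kappa=\pm(\beta^2-j^2\gamma^2/4)^{1/2}$, $1\le j\le k$. By Rouché's theorem, each double zero opens at most one gap, and there are no other gaps. The double zeros with $\kappa>0$ open none. Indeed, they lie on the left half of the circle $|\zeta|=1$, at points near which $u_p$ is nonreal. Hence $\mathsf E$ has at most $k$ gaps.

Remling's theorem [15] states the following. If a finite union of compact intervals is both the essential spectrum of a bounded half-line Jacobi matrix and an essential support of its absolutely continuous spectrum, then the shifts of the matrix approach the isospectral torus of that set. This proves (2). ∎

## 4. Supercritical speeds

Let $a>1$. The function $\nu$ in (2.6) has minimal period
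$$T_0=\frac{2}{a+1}\,\mathsf K\Big(\frac{a-1}{a+1}\Big),$$
where $\mathsf K$ is the complete elliptic integral of the first kind, as a function of the modulus. No condition on $\gamma$ is needed in this section.

**Theorem 4.1.** *There is an $\varepsilon_0>0$ such that, whenever $\varepsilon\le\varepsilon_0$, there is a number $T_1=T_0+O(\varepsilon)$ with the following properties.*

1. *If $T_1/T=p/q$ is rational, there are $pT$-periodic functions $X_n$ such that $x_n(t)-2at-X_n(t)\to0$ for each $n$.*
2. *If $T_1/T$ is irrational, there are continuous functions $X_n(t_1,t_2)$, of period $T$ in $t_1$ and $T_1$ in $t_2$, such that $x_n(t)-2at-X_n(t,t)\to0$ exponentially for each $n$.*

*In both cases the limiting motion solves (1.1), and the velocities converge as well.*

The main step is to show that $u_*=-\kappa-v_*$ is an exponentially stable cycle of (2.1) with $g=0$.

The surface $\mathcal R$ has genus one, and a neighborhood of $\overline U$ embeds in it. The function $v_*(t,\cdot)$ has one finite pole, the simple pole $(\xi,y)=(\nu,\dot\nu/2)$. It runs around the oval over $[0,\alpha^2]$. Choose $t_*$ so that its position $\mathsf p$ at time $0$ lies in the open lower sheet.

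Let $D$ now be a smoothly bounded, symmetric neighborhood of $\overline U$. Take it so thin that $\mathsf p\notin\overline D$ and that Theorem 2.5 applies on $\overline D$. Let $\mathcal X$ be the space of functions that are continuous on $\overline D$, holomorphic in $D$, and vanish at $z=0$.

Then $u_*(0)\in\mathcal X$. Starting (2.2) from $(P,Q)=(u,1)$, we see that the time-$T_0$ map for $g=0$ is smooth near this fixed point. Let $\mathcal L$ be its derivative there.

**Lemma 4.2.** *The number $1$ is an algebraically simple eigenvalue of $\mathcal L$, with eigenvector $\dot u_*(0)$. The rest of the spectrum lies in a disc about $0$ of radius less than one.*

*Proof.* Let $\psi$ solve (2.5) with $r=r_*$, $\psi(0)=1$ and $\dot\psi(0)=v_*(0)$. Then $\psi(t+T_0)=\varrho\,\psi(t)$, with $\varrho$ holomorphic on the lower sheet. On this sheet, $\psi$ is square integrable at $-\infty$ for nonreal $\xi$, by the proof of Theorem 2.5. So $|\varrho|>1$ at those points. By the minimum modulus principle, $|\varrho|>1$ on the whole open lower sheet, which contains $\partial D$.

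Let $(\hat u,\hat r)$ solve the linearization of (2.1) with $\hat u(0)=f$. Then
$$\frac d{dt}(\psi^2\hat u)=\psi^2\hat r,\qquad\mathcal Lf=\varrho^{-2}\Big(f+\int_0^{T_0}\psi^2\hat r\,dt\Big).\tag{4.1}$$
This holds through the zeros of $\psi$, because $\psi^2\hat u$ is a Wronskian of $\psi$ and its variation. The maximum principle gives
$$\|\mathcal Lf\|\le\varrho_0\|f\|+C\|\hat r\|_{C[0,T_0]},\qquad\varrho_0=\max_{\partial D}|\varrho|^{-2}<1.$$

The map $f\mapsto\hat r$ is bounded into $C^1[0,T_0]$, and hence compact into $C[0,T_0]$. So for $|\omega|>\varrho_0$, the operator $\omega-\mathcal L$ has finite-dimensional kernel and closed range. It is invertible for large $|\omega|$, so its index is zero. By the analytic Fredholm theorem, the spectrum in $|\omega|>\varrho_0$ consists of isolated eigenvalues of finite multiplicity.

Let $\mathcal Y$ be the finite-dimensional spectral subspace for $|\omega|\ge1$. For $f\in\mathcal Y$, the vectors $\mathcal L^{-j}f$ grow at most polynomially, and so does $\hat r$ as $t\to-\infty$. Iterating (4.1) backwards gives
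$$f=\int_{-\infty}^0\psi^2\hat r\,dt\qquad\text{on }D\setminus\overline U.$$
The right-hand side is meromorphic on the whole lower sheet, with at most a double pole at $\mathsf p$ and no other pole. Thus $f$ extends to a meromorphic function on $\mathcal R$ that vanishes at infinity and has polar divisor at most $2\mathsf p$.

By the Riemann–Roch theorem, such functions form a space of dimension one. Since $0\ne\dot u_*(0)\in\mathcal Y$, the lemma follows. ∎

We use the following form of the invariant graph theorem [14, Part I]. Let $\mathcal L_1$ be an operator of norm less than one on a Banach space, and let $\mathcal O'\subset\mathcal O$ be balls about $0$ of different radii. Let $\Pi:\mathbb R\times\mathcal O\to\mathbb R\times\mathcal O'$ be smooth, with bounded derivatives, and commute with translation by $T$. Suppose that $D\Pi$ is uniformly close enough to $\operatorname{diag}(1,\mathcal L_1)$, in terms of $\|\mathcal L_1\|$ only. Then $\Pi$ has an invariant $T$-periodic $C^2$ graph over $\mathbb R$, on which it induces an increasing $C^2$ diffeomorphism. Every orbit approaches an orbit on the graph exponentially.

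*Proof of Theorem 4.1.* We restrict to functions that are real for real $z$. Let $\ell\ne0$ satisfy $\ell\circ\mathcal L=\ell$. By Lemma 4.2, $\ell(\dot u_*(0))\ne0$, and $\mathcal L_1=\mathcal L|_{\ker\ell}$ has norm less than one in an equivalent norm.

Start (2.1) at time $\tau$ from $u_*(0)+\eta$, with $\eta\in\ker\ell$ small. By the implicit function theorem, the solution returns to $u_*(0)+\ker\ell$ at a time $\tau'$ near $\tau+T_0$. This defines a smooth map $\Pi_g(\tau,\eta)=(\tau',\eta')$ with bounded derivatives, which commutes with translation by $T$. For $g=0$,
$$\Pi_0(\tau,\eta)=(\tau+T_0,\mathcal L_1\eta)+O(\|\eta\|^2).$$

We have $\Pi_g-\Pi_0=O(\varepsilon)$ in $C^1$, uniformly in $T$. Indeed, write (2.2) as $\dot{\mathbf y}=\mathbf V(g,\mathbf y)$, with flow $\Phi(t,\tau,\mathbf y)$. Gronwall's inequality gives the estimate for $\Phi$ and $D_{\mathbf y}\Phi$. The time derivatives are
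$$\partial_t\Phi=\mathbf V(g(t),\Phi),\qquad\partial_\tau\Phi=-D_{\mathbf y}\Phi\,\mathbf V(g(\tau),\mathbf y),$$
and do not involve $\dot g$.

So the invariant graph theorem applies in a fixed small ball. Since $\|\eta'\|\le c\|\eta\|+C\varepsilon$ with $c<1$, the graph has height $O(\varepsilon)$. The induced diffeomorphism $\Theta$ therefore satisfies
$$\Theta(\tau+T)=\Theta(\tau)+T,\qquad\Theta(\tau)=\tau+T_0+O(\varepsilon).$$
Let $T_1=\lim_j\Theta^j(\tau)/j$. Denote by $u_\tau(t)$, $t\in\mathbb R$, the solution that passes through the graph at time $\tau$. Then
$$u_{\Theta(\tau)}=u_\tau,\qquad u_{\tau+T}(t+T)=u_\tau(t).\tag{4.2}$$

By Theorem 2.5, the unforced solution comes arbitrarily close to $u_*(0)$ in $\mathcal X$. By Corollary 2.2, so does the forced solution if $\varepsilon$ and $|\mu-\mu_0|$ are small. It then crosses the section inside the fixed ball. Consequently there is a $\tau$ such that $u(t)-u_\tau(t)\to0$ exponentially, uniformly near $z=0$.

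If $T_1/T=p/q$, then Poincaré's theory of circle maps [7, Chapter 11] gives $\Theta^{qj}(\tau)-jpT\to\tau_*$, where $\Theta^q(\tau_*)=\tau_*+pT$. By (4.2), $u_{\tau_*}$ has period $pT$, and $u-u_{\tau_*}\to0$ near $z=0$.

If $T_1/T$ is irrational, Denjoy's theorem for $C^2$ diffeomorphisms [7, Chapter 12] gives a homeomorphism $\phi$ of $\mathbb R$ with $\phi(t+T)=\phi(t)+T$ and $\Theta(\phi(t))=\phi(t+T_1)$. We may assume that $\phi(0)=\tau$. By (4.2),
$$Y(t_1,t_2)=u_{\phi(t_1-t_2)}(t_1)$$
has period $T$ in $t_1$ and $T_1$ in $t_2$, and $Y(t,t)=u_\tau(t)$.

In both cases, every point of the limiting cycle or torus is a limit of pairs $(g(t_j),u(t_j))$. Its $u$-component is close to some $u_*(t)$, and so is nonreal at $z=i$. Lemma 2.3 now transfers the convergence to the lattice variables, as in Step 3 of the proof of Theorem 3.1. The limiting motion solves (1.1) because it is the limit of $x_n(t+jT)-2ajT$ along a suitable sequence of integers $j$. ∎

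## 5. Example: phase locking

We finally show that case (1) of Theorem 4.1 occurs on intervals of frequencies. Let $\gamma_*=2\pi/T_0$.

**Theorem 5.1.** *Let $a>1$, let $h_0$ be smooth, nonconstant and $2\pi$-periodic, and let $p\ge1$ be an integer. There are $c,\delta_0>0$ such that, for $h(t)=\delta h_0(\gamma t)$ with*
$$0<\delta<\delta_0,\qquad|\gamma-p\gamma_*|<c\delta,$$
*the limiting motion has period $pT$. If $p\ge2$, it does not have period $T$.*

*Proof.* Let $z_1,z_2,z_3\in\overline U$ be the finite branch points of $\mathcal R$. There $\kappa_j=0,\alpha,\beta$ and $\xi_j=\kappa_j^2$. Put $F_j=\xi_j-\nu(t)$ and $d_j=1/R'(\xi_j)$. Then
$$\sum d_j=\sum d_j\xi_j=0,\qquad\sum\frac{d_j}{F_j}=-\frac1{R(\nu)},\qquad\sum d_j\kappa_j=-\frac1{2a(a^2-1)}.\tag{5.1}$$

At $z_j$ we have $v_*=\dot F_j/(2F_j)$, so $\psi^2$ is a constant multiple of $F_j$. Since $\sum d_jF_j=0$, equation (4.1) shows that $\sum d_jF_j\hat u(z_j)$ is constant in time. We may therefore take $\ell(f)=\sum d_jF_j(0)f(z_j)$. By (5.1),
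$$\ell(\dot u_*(0))=\sum d_j\Big(\frac{\ddot\nu}2+\frac{\dot\nu^2}{2F_j}\Big)=-\frac{\dot\nu^2}{2R(\nu)}=-2.$$

The term of first order in $g$ in (2.1) is $-2g(\kappa u_*^2+r_*u_*)$. By (2.11), at $z_j$,
$$F_j(\kappa_ju_*^2+r_*u_*)=-\tfrac12\kappa_j\ddot\nu-\xi_j\dot\nu+\tfrac12r_*\dot\nu.$$
So when this term is included in the linearization,
$$\frac d{dt}\sum d_jF_j\hat u(z_j)=-\frac{g\,\ddot\nu}{2a(a^2-1)}.$$
The invariant graph has height $O(\varepsilon)$. Solving for the return time, we obtain
$$\Theta(\tau)=\tau+T_0-\frac1{4a(a^2-1)}\int_0^{T_0}g(\tau+t)\,\ddot\nu(t)\,dt+O(\varepsilon^2).\tag{5.2}$$

Let $g_0$ be the primitive of $h_0$ minus its mean, with $g_0(0)=0$. Then $g(t)=\delta g_0(\gamma t)/\gamma+O(\delta^2)$. For $|\gamma-p\gamma_*|\le\delta$, formula (5.2) becomes
$$\Theta(\tau)-\tau-pT=T_0-pT+\delta\,\mathcal M(\gamma\tau)+O(\delta^2),$$
where $\mathcal M(\vartheta)$ is a nonzero multiple of $\int_0^{T_0}g_0(\vartheta+p\gamma_*t)\,\ddot\nu(t)\,dt$.

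All Fourier coefficients of $\operatorname{sn}^2$ are nonzero [18, §22.11]. So $\mathcal M$ does not vanish identically. It has mean zero, and therefore takes both signs. For small $c$ and $\delta_0$, the equation $\Theta(\tau)=\tau+pT$ thus has a solution. Hence $T_1=pT$, and Theorem 4.1(1) applies with $q=1$.

On a time interval of length $2T_0$, the limiting function $r$ is within $O(\delta)$ of a translate of $r_*$, whose minimal period is $T_0$. For $p\ge2$ and small $\delta$, it therefore cannot have period $T=T_0/p+O(\delta)$. ∎
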